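\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{fac}[theo]{Fact}
\theoremstyle{definition}
\newtheorem{ttt}[theo]{}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{nota}[theo]{Notation}
\newtheorem{rem}[theo]{Remark}
\newtheorem{rems}[theo]{Remarks}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbf P}
\newcommand{\calA}{\mathscr A}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
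\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\title{On the number of surfaces with a large Picard group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\begin{ttt}
This note is about how often a surface over a number field has an unexpectedly large geometric Picard group. We show that the uniformity conjectures of Shafarevich and V\'arilly-Alvarado hold for all $K3$~surfaces of height at most~$B$, with only $O(B^\varepsilon)$ exceptions. For surfaces of degree $d\geq9$ in~$\bP^3$, we prove an asymptotic formula for the number of those of geometric Picard rank greater than~$1$.
\end{ttt}

\begin{ttt}
For an individual $K3$~surface, Picard rank~$1$ may be certified by reduction modulo primes. This goes back to R.~van~Luijk~\cite{vL}. A.-S.~Elsenhans and J.~Jahnel~\cite{EJ} strengthened the test by viewing the Picard group as a Galois submodule of \'etale cohomology, and F.~Charles~\cite{Ch} determined the least Picard rank that a reduction can have.

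The surfaces as a whole are much less understood. I.\,R.~Shafarevich~\cite{Sh} conjectured that $|\disc\Pic(X_{\Qb})|$ is bounded when $X$ runs through the $K3$~surfaces over number fields of bounded degree. A.~V\'arilly-Alvarado~\cite{VA} made a similar conjecture for the Brauer group. The main results in this direction are the following.
\begin{itemize}
\item[i)] In any family, the fibers at which the Picard rank jumps form a thin set~\cite{Te,An}. Among equations with coefficients at most~$B$, the large sieve then saves a factor of about $B^{1/2}$~\cite{Se}. For the analogous problem on endomorphisms of abelian varieties, D.~Masser~\cite{Ma} confined the exceptions to a hypersurface of degree $(\log B)^{O(1)}$.
\item[ii)] In a one-parameter family, only finitely many jumps are defined over fields of bounded degree~\cite{CT}. For $l$ fixed, the $l$-primary parts of the Brauer groups in such a family of $K3$~surfaces are bounded~\cite{CC}.
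\item[iii)] Both conjectures are true for $K3$~surfaces of CM~type~\cite{OS}. In general, they would follow from Coleman's conjecture~\cite{OSZ}. See~\cite{Val} for consequences of the Bombieri-Lang conjecture.
\end{itemize}
\end{ttt}

\begin{ttt}
{\bf The results.}
Number fields are subfields of $\Qb\subset\C$, and $G_k:=\Gal(\Qb/k)$. The height $H(X)$ of a $K3$~surface is the exponential of the Faltings height of its Kuga-Satake variety, see Definition~\ref{height}. In a given family, such as $w^2=f_6(x,y,z)$, one may use the naive height of the equation instead.
\end{ttt}

\begin{theo}\label{thA}
For every $n\geq1$ and $\varepsilon>0$, there is a constant~$C$ with the following property. For $B\geq3$, consider all $K3$~surfaces $X$ over all number fields~$k$ of degree at most~$n$ such that $H(X)\leq B$ and
$$|\disc\Pic(X_{\Qb})|\cdot\#\Br(X_{\Qb})^{G_k}>C\,.$$
These surfaces fall into at most $CB^\varepsilon$ isomorphism classes over\/~$\Qb$.
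\end{theo}

There is no assumption on the degree of a polarization or on the reduction of~$X$. All primes dividing the order of the Brauer group are treated at once. For comparison, the number of all $K3$~surfaces over~$\Q$ of height at most~$B$ grows at least like a fixed power of~$B$.

\begin{theo}\label{thB}
Let $d\geq9$ and $\nu:=\binom{d+3}3$. The number of forms of degree~$d$ in $\Z[x_0,\ldots,x_3]$ that have coefficients of absolute value at most~$B$ and define a smooth surface of geometric Picard rank greater than~$1$ is
$$\gamma_d\,B^{\nu-d-1}+O_{d,\varepsilon}(B^{\nu-d-2+\varepsilon})\,.$$
Here, $\gamma_d>0$ is the constant given in~\eqref{gamma}. Up to the error term, all these surfaces contain a line defined over\/~$\Q$.
\end{theo}

This is the counterpart for Picard groups of van der Waerden's problem of counting the polynomials with a non-generic Galois group, cf.~\cite{Bh}. Rational lines take the place of rational roots. Behind it, there is a result valid for every family of surfaces.

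\begin{theo}\label{thC}
Let $S\subseteq\bP^a_\Q$ be a quasi-projective variety and $(X_s)_{s\in S}$ a smooth projective family of surfaces. Given $n$ and~$\varepsilon$, there are constants $C$ and~$D$ such that, for every $B\geq3$, there exist at most $CB^\varepsilon$ irreducible closed subvarieties $Y\subseteq S_\C$ of degree at most~$D$ with the following property.

Every $s\in S(\Qb)$ of degree at most~$n$ and height at most~$B$ lies on one of these subvarieties~$Y$ such that the geometric Picard rank of~$X_t$ is at least that of~$X_s$, for all $t\in Y(\C)$.
\end{theo}

\begin{ttt}
{\bf The method.}
As in~\cite{EJ}, we start from the Galois module structure. Divisors and Brauer classes yield Galois invariants in the cohomology modulo~$N$. Thus, the point~$s$ lifts to a point of bounded degree on a covering of level~$N$. The determinant method places these lifts on few subvarieties, whose degrees are bounded \emph{independently of~$N$}. Along such a subvariety, the Galois invariants become monodromy invariants. But bounded degree leaves only finitely many possibilities for the monodromy group. We choose $N$ after this finite list is known.
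\end{ttt}

\begin{rems}
a) The determinant method is due to Bombieri-Pila~\cite{BP} and Heath-Brown~\cite{HB}. The idea of iterating it on an \'etale covering is taken from Ellenberg, Lawrence, and Venkatesh~\cite{ELV}, who proved that integral points on moduli spaces are sparse. See also~\cite{BM,Chiu}. Memariansorkhabi~\cite{Me} treats rational points on torsion level coverings of Hilbert modular varieties. Lifting exceptional points to coverings is the starting point of~\cite{CT}. For the Brauer group, the level has to grow with~$B$. We therefore need estimates that are polynomial in the degree, as in~\cite{CCDN}.

b) We do not prove the two conjectures themselves. The constant in Theorem~\ref{thA} depends on~$\varepsilon$, and the exceptional set might be infinite. Also, our argument for Theorem~\ref{thB} does not cover the degrees $4\leq d\leq8$.
\end{rems}

\section{Points of bounded height on a covering}

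\begin{nota}
Unless stated otherwise, a variety is a reduced quasi-projective scheme over~$\Q$. We write $H$ for the absolute multiplicative Weil height on projective space and $h:=\log H$. The degree of a point~$P$ is $[\Q(P):\Q]$. The letter~$c$ denotes positive constants, which may change from one occurrence to the next.

For a morphism~$\varphi$ of embedded varieties, one has $h(\varphi(P))\leq c(h(P)+1)$. If $\varphi$ is quasi-finite then, conversely,
\begin{equation}\label{qf}
h(P)\leq c\,(h(\varphi(P))+1)\,.
\end{equation}
Indeed, on a dense open subset, the affine coordinates of~$P$ satisfy monic equations whose coefficients are regular functions of~$\varphi(P)$. Noetherian induction gives the claim.
\end{nota}

The next lemma is a crude form of \cite[Theorem~14]{HB}. We include a proof, as we need it for algebraic points and uniformly in the degree.

\begin{lem}\label{det}
Given $m,n\geq1$, there are constants $e_0$ and~$c$ with the following property. Let $F\in\Z[x_0,\ldots,x_{m+1}]$ be a form of degree $e\geq e_0$ that is irreducible over\/~$\Q$, and let $R\geq3$. Then there is a form~$G$ over\/~$\Q$, not divisible by~$F$, such that
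$$\deg G\leq c\,(e\log R)^c\,R^{\,c\,e^{-1/m}}$$
and $G$ vanishes at all zeros of~$F$ of degree at most~$n$ and height at most~$R$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of these zeros. It is finite and Galois invariant. We may suppose that $F$ is primitive. Absolute values extend the usual ones on~$\Q$, and $\|.\|_v$ is the maximum norm. A place~$v$ of a number field~$K$ is given the weight $w_v:=[K_v:\Q_v]/[K:\Q]$.

\emph{First step. The size of~$F$.}
The space of forms of degree~$e$ vanishing on~$\Sigma$ is defined over~$\Q$. If its dimension exceeds~$1$, we are done. Otherwise, Cramer's rule shows $\log\|F\|_\infty\leq ce^c\log R$.

\emph{Second step. Bad primes.}
The points at which $\nabla F$ vanishes lie on a non-zero partial derivative of~$F$. We take this as one factor of~$G$ and remove those points from~$\Sigma$. For $P\in\Sigma$ and a place~$v$ of~$\Q(P)$, put
$$\lambda_v:=\log\big(\|P\|_v^{e-1}/\|\nabla F(P)\|_v\big)\,.$$
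Then $\sum_vw_v\lambda_v\leq(e-1)\log R$. At the infinite places, $\lambda_v\geq-ce^c\log R$. At the finite places, $\lambda_v\geq0$. Call a prime~$p$ \emph{bad} for~$P$ if $\lambda_v>0$ for some $v|p$. Such a place has $w_v\lambda_v\geq(\log2)/n$. Hence, there is an integer $u\leq ce^c\log R$ such that no $P\in\Sigma$ has more than $u$ bad primes.

\emph{Third step. The determinant.}
Fix a prime~$p$ and a place of~$\Qb$ above it. To each $P\in\Sigma$ for which $p$ is not bad, associate the set of the reductions of all its conjugates. This is a set of at most $n$ points of $\bP^{m+1}(\F_{p^{n!}})$. In this way, these points~$P$ are divided into at most $p^c$ Galois invariant classes.

Suppose that one class is not contained in any hypersurface of degree $e-1$ over~$\Q$. Let $\phi_1,\ldots,\phi_M$ be the monomials of degree $e-1$, so that $e^{m+1}/(m+1)!\leq M\leq e^{m+1}$. Then the class contains points $P_1,\ldots,P_M$ such that $\Theta:=\det(\phi_i(P_j))\neq0$.

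Let $v|p$ be a place of a number field containing all their coordinates. The $P_j$ have at most $n$ different reductions at~$v$. Thus, $t:=\lceil M/n\rceil$ of them have the same reduction, which is a smooth point of $F=0$. Normalize these $t$ points so that one common coordinate is~$1$ and all are $v$-integral. Subtract from the other coordinates the Teichm\"uller lifts of their reductions. By the implicit function theorem, $m$ of the differences, say $z_1,\ldots,z_m$, are local parameters, and every $\phi_i$ is a power series in them with integral coefficients. Further, $|z_i(P_j)|_v\leq p^{-1/n}$, since the ramification indices are at most~$n$.

Consequently, each $t\times t$ minor formed from these $t$ points is a convergent integral linear combination of determinants $\det(z^{\alpha_i}(P_j))$ with distinct exponents~$\alpha_i$. There are at most $(j+1)^m$ monomials of degree at most~$j$. Therefore,
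$$\sum_{i=1}^t|\alpha_i|\geq\sum_{i=1}^t(i^{1/m}-1)\geq\tfrac14\,t^{1+1/m}$$
when $e_0$ is large enough. Laplace expansion shows
$$|\Theta|_v\leq p^{-M^{1+1/m}/(4n^3)}\prod_j\|P_j\|_v^{e-1}$$
for every $v|p$. Using the trivial estimates at the other places, we obtain from the product formula that
$$\frac{M^{1+1/m}}{4n^3}\log p\leq\log M!+Me\log R\,.$$
This means $p\leq Q:=R^{\,c\,e^{-1/m}}$.

\emph{Fourth step. Conclusion.}
Take the first $u+1$ primes greater than~$Q$. By Chebyshev's estimate, they are at most $c(Q+u)^2$. Every point of~$\Sigma$ belongs to a class for one of them. Each such class is annihilated by a non-zero form of degree $e-1$. Multiply all these forms.
\end{proof}

\begin{nota}
Let $S\subseteq\bP^a$ be a variety and $\pi\colon S'\to S$ a finite \'etale morphism. Let $W$ be an irreducible closed subvariety of $S'$ or~$S'_\C$, of dimension~$m$. By $\delta(W)$, we denote the number of geometric points of~$W$ that lie above a general linear subspace of codimension~$m$ in~$\bP^a$.
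\end{nota}

\begin{defi}
Let $\Lambda\geq2$ be an integer. We call $S'$ \emph{$\Lambda$-bounded} if the following holds.
\begin{itemize}
\item[i)] The sum of $\delta(W)$ over the irreducible components of~$S'$ is at most~$\Lambda$.
\item[ii)] For some $b\leq\Lambda$, there is a morphism $y\colon S'\to\bP^b$ that is injective on every geometric fiber of~$\pi$ and satisfies $h(y(P))\leq\Lambda(h(\pi(P))+1)$ for all $P\in S'(\Qb)$.
\end{itemize}
By~\eqref{qf}, every $S'$ is $\Lambda$-bounded for some~$\Lambda$.
\end{defi}

\begin{prop}\label{cover}
Given $a$, $n$, and~$\varepsilon$, there are constants $c$ and~$D$ with the following property. Let $S'$ be $\Lambda$-bounded and $B\geq3$. Then the points $P\in S'(\Qb)$ of degree at most~$n$ such that $H(\pi(P))\leq B$ lie on at most $c(\Lambda\log B)^cB^\varepsilon$ irreducible closed subvarieties $W\subseteq S'$ with $\delta(W)\leq D$.
\end{prop}

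\begin{proof}
In this proof, the constants~$c$ depend only on $a$ and~$n$. Let $D$ be larger than~$n$ and than the numbers~$e_0$ for $m\leq a$. Consider an irreducible closed $W\subseteq S'$ of dimension $m\geq1$ such that $\delta:=\delta(W)>D$. The map $(\pi,y)$ is injective on geometric points. Hence, $W$ is birational to the closure $\overline W\subseteq\bP^a\times\bP^b$ of its image. Denote the two hyperplane classes by $\eta_1$ and~$\eta_2$.

For $i<m$, the class $\eta_1^{m-1-i}\eta_2^i\cdot\overline W$ is represented by an effective one-cycle whose components lie generically in the image of~$W$. On each component, the height associated with $\Lambda\eta_1-\eta_2$ is bounded below. Hence, this class has non-negative degree there. By induction, $\eta_1^{m-i}\eta_2^i\cdot\overline W\leq\Lambda^i\delta$ for all $i\leq m$. Embed $\overline W$ by the monomials of bidegree $(\Lambda,1)$. Its degree~$e$ then satisfies
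$$\Lambda^m\delta\leq e\leq(2\Lambda)^m\delta\,.$$

We project $\overline W$ to a hypersurface. Choose linear forms $l_0,\ldots,l_m$ such that $l_j$ does not vanish identically on any of the at most $e$ geometric components of $\overline W\cap\{l_0=\ldots=l_{j-1}=0\}$. They define a finite map of degree~$e$ onto~$\bP^m$. Choose $l_{m+1}$ such that $l_{m+1}/l_0$ separates the $e$ points of a general fiber. Each time, at most $e^2$ hyperplanes have to be avoided. Thus, the coefficients may be taken from $\{0,\ldots,e^2\}$. The image of~$\overline W$ in~$\bP^{m+1}$ is a hypersurface of degree~$e$, irreducible over~$\Q$.

The points in question are mapped to points of height at most $R:=(2e)^{a+3}B^{3\Lambda}$. As $e^{1/m}\geq\Lambda D^{1/a}$, we have
$$R^{\,e^{-1/m}}\leq c\,B^{\,3D^{-1/a}}.$$
Observe that $\Lambda$ has disappeared from the exponent. Let $G$ be the form provided by Lemma~\ref{det}. It cuts out on~$W$ irreducible subvarieties~$W_j$ of dimension $m-1$, which contain all our points on~$W$. They satisfy
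$$\sum_j\delta(W_j)\leq\deg G\cdot(\Lambda\eta_1+\eta_2)\eta_1^{m-1}\cdot\overline W\leq c\,(\Lambda\delta\log B)^c\,B^{\,cD^{-1/a}}.$$

Now start with the components of~$S'$ and apply this construction to every subvariety of positive dimension with $\delta>D$. The process stops after at most $a$ rounds. The sum of $\delta$ over all the subvarieties obtained is still at most $c(\Lambda\log B)^cB^{\,cD^{-1/a}}$. Closed points of degree greater than~$n$ may be dropped. Finally, choose $D$ such that $cD^{-1/a}\leq\varepsilon$.
\end{proof}

\section{Galois modules and monodromy}

\begin{defi}
An \emph{arithmetic local system} on~$S$ consists of a local system~$L$ of lattices on~$S(\C)$ and a compatible system of finite \'etale group schemes~$L_N$ over~$S$, for $N\geq1$, whose complex points form $L/NL$. Here, a lattice is a free $\Z$-module of finite rank, equipped with an integral symmetric bilinear form.

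For $s\in S(k)$, the group $G_k$ operates on $L_s\otimes\widehat\Z$. We suppose that $L$ has constant rank and write $S_N$ for the $(\rk L)$-fold fiber power of~$L_N$ over~$S$.
\end{defi}

\begin{ttt}
Let $S'\to S$ be finite \'etale and $V\subseteq S'_\C$ irreducible and closed. Choose a resolution of singularities $\widetilde V\to V$ and a base point on~$\widetilde V$, with image $s\in S(\C)$. The \emph{monodromy group} of~$V$ is the image $\Gamma\subseteq\Aut(L_s)$ of the fundamental group of~$\widetilde V$. Up to isomorphism, the pair $(L_s,\Gamma)$ may be computed on any smooth, dense, Zariski open subset of~$V$.
\end{ttt}

\begin{lem}\label{fin}
Fix $S$, $L$, and~$D$. Let $S'$ be arbitrary and $\delta(V)\leq D$.

{\rm a)} The pairs $(L_s,\Gamma)$ fall into finitely many isomorphism classes.

{\rm b)} There is an integer $\kappa\geq1$ such that, for all these pairs and all~$N$,
$$\kappa\cdot(L_s/NL_s)^\Gamma\subseteq L_s^\Gamma/NL_s^\Gamma\,.$$
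\end{lem}

\begin{proof}
a) The image $Y\subseteq S_\C$ of~$V$ has degree at most~$D$. Above $Y_{\rm reg}$, the variety $V$ is a connected covering with at most $D$ sheets. Thus, $\Gamma$ has index at most~$D$ in the monodromy group of~$Y_{\rm reg}$. By the theory of Chow varieties, the sets $Y_{\rm reg}$ are the fibers of a semi-algebraic family. By Hardt's theorem~\cite{Ha}, the base is a finite union of path-connected pieces over which the family is topologically trivial. Over each piece, the monodromy representation is constant up to isomorphism. The fundamental groups are finitely generated and, therefore, have only finitely many subgroups of index at most~$D$.

b) It suffices to consider one pair. Let $\gamma_1,\ldots,\gamma_t$ generate~$\Gamma$ and define $\theta\colon L_s\to L_s^t$ by $v\mapsto(\gamma_iv-v)_i$. Let $\kappa$ annihilate the torsion of the cokernel. If $\theta(v)=Nw$ then $\kappa w=\theta(u)$ for some~$u$. Hence, $\kappa v-Nu\in L_s^\Gamma$.
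\end{proof}

\begin{prop}\label{key}
Given $S$, $L$, $n$, and~$\varepsilon$, there are constants $c$, $D$, $\kappa$, and~$\Delta_0$ with the following property. Let $N\geq1$ and $B\geq3$, and let $S_N$ be $\Lambda$-bounded. Then there is a set $\mathscr Y_N$ of at most $c(\Lambda\log B)^cB^\varepsilon$ irreducible closed subvarieties of~$S_\C$, of degree at most~$D$, such that the following is true.

Let $[k:\Q]\leq n$ and $s\in S(k)$ with $H(s)\leq B$. Then there are a smooth connected complex variety~$\widetilde V$, mapping onto some $Y\in\mathscr Y_N$, and a point of\/~$\widetilde V$ above~$s$, such that the primitive sublattice $I:=H^0(\widetilde V,L)\subseteq L_s$ satisfies
$$|\disc I|\leq\Delta_0\qquad\text{and}\qquad\kappa\cdot(L_s/NL_s)^{G_k}\subseteq I/NI\,.$$
\end{prop}

\begin{proof}
Take $D$ from Proposition~\ref{cover}. It does not depend on~$N$. Lemma~\ref{fin} provides $\kappa$ and a bound $\Delta_0$ for $|\disc L_s^\Gamma|$. Apply Proposition~\ref{cover} to~$S_N$. Each of the resulting subvarieties has at most $D$ geometric components~$V$. Let $\mathscr Y_N$ consist of their images in~$S_\C$.

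The group $(L_s/NL_s)^{G_k}$ is generated by $\rk L$ elements. These define a $k$-rational point of~$S_N$, which lies on one of the~$V$. Over $\widetilde V$, the generators extend to global sections of $L/NL$. Hence, $(L_s/NL_s)^{G_k}\subseteq(L_s/NL_s)^\Gamma$. As $I=L_s^\Gamma$, the assertion follows.
\end{proof}

\begin{ttt}\label{fixed}
We will use the theorem of the fixed part~\cite[4.1.2]{De}. Suppose that $L$ is a subvariation of Hodge structures of the cohomology of a smooth projective family, up to Tate twist. Then $I\subseteq L_s$ is a Hodge substructure, and the Hodge structure on~$I$ does not depend on the point of~$\widetilde V$.
\end{ttt}

\begin{proof}[Proof of Theorem~\ref{thC}]
Let $L$ be formed by the groups $H^2(X_s(\C),\Z(1))$ modulo torsion, with the intersection form. \'Etale cohomology makes it an arithmetic local system. We may treat the connected components of~$S$ separately. Let $P_s\subseteq L_s$ be the lattice of Hodge classes. By Lefschetz's theorem, this is the N\'eron-Severi group modulo torsion. The Galois group operates on it via a finite group, whose order is bounded in terms of $\rk L$ by Minkowski's theorem. After enlarging~$n$, we may suppose that $s\in S(k)$ and $G_k$ operates trivially on~$P_s$.

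Apply Proposition~\ref{key} with $\varepsilon/2$ and one fixed $N>\kappa\Delta_0$. This gives $O(B^\varepsilon)$ subvarieties. The lattice~$I$ is a Hodge substructure containing an ample class. By the Hodge-Riemann relations, $\Delta:=|\disc I|\neq0$. The orthogonal projection ${\rm pr}\colon L_s\to I\otimes\Q$ respects the Hodge structures and satisfies $\Delta\cdot{\rm pr}(L_s)\subseteq I$.

Assume that $P_s\not\subseteq I$. Then there is a primitive vector $x\in P_s$ with ${\rm pr}(x)=0$. Write $\kappa x=v+Nw$ for $v\in I$ and $w\in L_s$. Projection yields $\Delta v=-N\Delta\,{\rm pr}(w)\in NL_s$. Hence, $\kappa\Delta x\in NL_s$. Thus, $N$ divides $\kappa\Delta$, a contradiction.

Consequently, $P_s\subseteq I$. By~\ref{fixed}, its elements are Hodge classes at every point of~$\widetilde V$. They are divisor classes, again by Lefschetz's theorem.
\end{proof}

\section{$K3$ surfaces}

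\subsection*{The Kuga-Satake family}

\begin{defi}\label{height}
Let $X$ be a $K3$~surface over a number field and $T\subset H^2(X(\C),\Z(1))$ its transcendental lattice. Denote the full Clifford algebra by $C(T)$. The period of~$X$ determines an even element of $C(T)\otimes\R$ of square~$-1$. Left multiplication by it makes $A(X):=(C(T)\otimes\R)/C(T)$ an abelian variety, the \emph{Kuga-Satake variety}. It is defined over~$\Qb$, as the proof of Lemma~\ref{comp} shows. We put
$$H(X):=\exp h_F(A(X))\,,$$
where $h_F$ is the stable Faltings height.
\end{defi}

To deal with all polarizations at once, we use the uniform Kuga-Satake construction of She~\cite{She} and Orr-Skorobogatov~\cite[Section~4]{OS}, see also \cite[Sections~5 and~6]{OSZ}.

\begin{fac}\label{KS}
There are a smooth variety~$S$, a polarized abelian scheme $\calA\to S$ with quasi-finite moduli map, an arithmetic local system~$L$ on~$S$, and a constant~$c_0$ such that the following holds.

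{\rm a)} The lattices $L_s$ are even and unimodular of signature $(2,26)$. They form a variation of Hodge structures of weight~$0$ with Hodge numbers $(1,26,1)$, whose period map is locally injective. We write $P_s\subset L_s$ for the lattice of Hodge classes.

{\rm b)} $H_1(\calA_s,\Z)$ is isomorphic to $C(L_s)$, with the Kuga-Satake Hodge structure. Left multiplication defines an embedding $\iota\colon L\to\End H_1(\calA,\Z)$ of variations of Hodge structures. It induces embeddings of $S$-group schemes $L_N\to\End(\calA[N])$.

{\rm c)} For every $K3$~surface $X$ over a number field~$k$, there are an extension $k'/k$ of degree at most~$c_0$, a point $s\in S(k')$, and a Hodge isometry $T\cong P_s^\perp$ such that $T\otimes\widehat\Z\to L_s\otimes\widehat\Z$ is $G_{k'}$-equivariant and $G_{k'}$ operates trivially on $P_s\otimes\widehat\Z$.
\end{fac}

\begin{rem}\label{KSrem}
Let us recall why $c_0$ does not depend on the polarization. The variety~$S$ is the canonical model of the GSpin Shimura variety of the lattice $L_\#:=U^2\oplus E_8(-1)^3$, at a fixed neat level. The primitive cohomology of every polarized $K3$~surface embeds primitively into~$L_\#$. Its isometries that are trivial on the discriminant group extend to~$L_\#$, by the identity on the complement. Hence, an orientation and the required level structure exist over an extension whose degree is bounded in terms of the level alone. The period map is defined over~$\Q$ and compatible with \'etale cohomology~\cite{Ri,MP}. Lifting from the orthogonal Shimura variety to~$S$ and trivializing the Galois operation on $\Pic(X_{\Qb})$ take two further extensions of bounded degree.

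Since $L_s$ and $H^2(X(\C),\Z)$ are unimodular, we have
\begin{equation}\label{disc}
|\disc\Pic(X_{\Qb})|=|\disc T|=|\disc P_s|\,.
\end{equation}
\end{rem}

We fix a projective embedding of~$S$.

\begin{lem}\label{bounded}
The covering $S_N$ is $\Lambda$-bounded for some $\Lambda\leq(2N)^c$.
\end{lem}

\begin{proof}
Condition~i) is clear. Let $g$ be the relative dimension of~$\calA$. Embed the fiber power $\calA^{29}$ into $S\times\bP^m$ by a symmetric, relatively very ample invertible sheaf. By the theorem of Silverman and Tate (\cite[Theorem~A]{Si}, \cite[Theorem~A.1]{DGH}), the naive and the canonical height on the fiber above~$s$ differ by at most $c(h(s)+1)$. In particular, this bounds the naive height of every torsion point.

A point of~$S_N$ above~$s$ is a tuple of endomorphisms $\varphi_1,\ldots,\varphi_{28}$ of $\calA_s[N]$. It is determined by its graph $\{(x,\varphi_1x,\ldots,\varphi_{28}x)\}$, a set of $N^{2g}$ torsion points in~$\bP^m$. Regard each of them as a linear form in $m+1$ variables and let $y$ be the product of these forms, up to scaling. This defines a morphism $y\colon S_N\to\bP^b$ with $b\leq(N^{2g}+1)^m$. It is injective on the fibers by unique factorization. Finally, $h(y)\leq cN^{2g}(h(s)+1)$.
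\end{proof}

\subsection*{The estimates of Masser and W\"ustholz}

\begin{fac}\label{MW}
Let $A$ be a polarized abelian variety over a number field~$k$ and $t:=\max(1,h_F(A))$. With constants depending only on $\dim A$, $[k:\Q]$, and the degree of the polarization, the following is true.

{\rm a) \cite{MW1}} The discriminant of\/ $\End(A_{\Qb})$ with respect to the Rosati form $\Tr(\varphi\psi^\dagger)$ is at most $ct^c$.

{\rm b) \cite{MW2}} There is a positive integer, at most $ct^c$, that annihilates the cokernel of\/ $\End(A)\to\End_{G_k}(A[N])$ for every~$N$.
\end{fac}

\begin{lem}\label{apriori}
Let $s\in S(k)$ and $t:=\max(1,h_F(\calA_s))$. With constants depending only on $[k:\Q]$, one has $|\disc P_s|\leq ct^c$. Further, there is a positive integer $\mu\leq ct^c$ such that $\mu\cdot(L_s/NL_s)^{G_k}\subseteq P_s/NP_s$ for every~$N$.
\end{lem}

\begin{proof}
The form $\Tr(\varphi\psi^\dagger)$ polarizes the variation $\End H_1(\calA,\Q)$. Clearing the denominators of the orthogonal projection onto $\iota(L)\otimes\Q$, we get a morphism of variations $\varpi\colon\End H_1(\calA,\Z)\to L$ with $\varpi\circ\iota=c_1$. The positive integer~$c_1$ does not depend on~$s$. The map $\varpi$ sends the endomorphisms of $\calA_{s,\Qb}$ onto a subgroup of finite index in~$P_s$. The second assertion follows by applying Fact~\ref{MW}.b) to $\iota(v)$, for $v\in(L_s/NL_s)^{G_k}$, and then projecting by~$\varpi$.

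By Fact~\ref{MW}.a) and Minkowski's second theorem, the endomorphism algebra is spanned by endomorphisms of Rosati norm at most $ct^c$. Thus, $P_s\otimes\Q$ is spanned by vectors $x\in P_s$ with $\Tr(\iota(x)\iota(x)^\dagger)\leq ct^c$. By the Clifford relation, $\Tr(\iota(x)^2)$ is a fixed non-zero multiple of $(x,x)$. The Cauchy-Schwarz inequality shows $|(x,x)|\leq ct^c$. As $P_s$ is definite, Hadamard's inequality bounds its discriminant.
\end{proof}

\begin{lem}\label{comp}
In Fact~\ref{KS}.c), the numbers $\max(1,\log H(X))$, $\max(1,h(s))$, and $t:=\max(1,h_F(\calA_s))$ agree up to factors bounded in terms of\/ $[k:\Q]$.
\end{lem}

\begin{proof}
For the last two, this is Faltings's comparison of~$h_F$ with the height on the moduli space~\cite[\S3]{Fa}, combined with Zarhin's trick and~\eqref{qf}.

Put $\Delta:=|\disc P_s|$. Then $\Delta L_s\subseteq T\oplus P_s$, so that $C(T\oplus P_s)$ has index at most $\Delta^c$ in $C(L_s)$. As a left $C(T)$-module, $C(T\oplus P_s)$ is free of rank $j:=2^{\rk P_s}$. We obtain an isogeny $A(X)^j\to\calA_{s,\C}$ of degree at most~$\Delta^c$. An isogeny changes $h_F$ by at most half the logarithm of its degree. By Lemma~\ref{apriori},
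$$|h_F(\calA_s)-j\log H(X)|\leq c\,(1+\log t)\,.$$
This implies the claim.
\end{proof}

\begin{lem}\label{FM}
Up to isomorphism, at most $c\Delta^c$ complex projective $K3$~surfaces have a transcendental lattice that is Hodge isometric to a given one of discriminant~$\pm\Delta$.
\end{lem}

\begin{proof}
By the Torelli theorem, the surface is determined by~$T$, the Picard lattice, and an isomorphism between their discriminant groups. There are at most $\Delta^{20}$ such isomorphisms.

It remains to see that there are at most $c\Delta^c$ non-degenerate lattices of rank at most~$20$ with $|\disc|\leq\Delta$. Such a lattice contains a vector~$v$ with $0<|(v,v)|\leq c\Delta$ \cite[Chapter~9, Section~3]{Ca}. It is an overlattice of $\Z v\oplus v^\perp$, and $|\disc v^\perp|\leq c\Delta^2$. A lattice of rank at most~$20$ and discriminant~$\pm\Delta'$ has at most $\Delta'^{20}$ integral overlattices. The assertion follows by induction on the rank.
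\end{proof}

\subsection*{Picard lattices and Brauer groups}

\begin{proof}[Proof of Theorem~\ref{thA}]
Let $X$ be defined over a field~$k$ of degree at most~$n$, and $H(X)\leq B$. Take $k'$ and~$s$ from Fact~\ref{KS}.c). By Lemma~\ref{comp}, $H(s)\leq B^{c_2}$ for a constant $c_2\geq1$ depending only on~$n$. By Lemma~\ref{apriori}, $\Delta:=|\disc P_s|$ and~$\mu$ satisfy $\mu\Delta\leq c_3(\log B)^{c_3}$.

Apply Proposition~\ref{key} with $c_0n$, $\varepsilon/(2c_2)$, and $B^{c_2}$ in place of $n$, $\varepsilon$, and~$B$. Do this for all
$$N\leq N_1:=\max\big(\kappa+1,\,c_3(\log B)^{c_3}\big)\,.$$
Let $E$ be the set of the zero-dimensional members of all these $\mathscr Y_N$. By Lemma~\ref{bounded}, $\#E\leq c(\log B)^cB^{\varepsilon/2}$. The point~$s$ determines~$T$. By Lemma~\ref{FM}, the surfaces with $s\in E$ fall into $O(B^\varepsilon)$ isomorphism classes over~$\C$, hence over~$\Qb$.

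Suppose from now on that $s\notin E$. For every $N\leq N_1$, the proposition yields a lattice $I_N\subseteq L_s$ that belongs to a subvariety~$Y$ of positive dimension. If $I_N\otimes\C$ contained the line $L_s^{1,-1}$ then, by~\ref{fixed}, the period map would be constant on~$Y$. This is impossible. Therefore, $I_N\subseteq P_s$, and
\begin{equation}\label{inv}
\kappa\cdot(L_s/NL_s)^{G_{k'}}\subseteq I_N/NI_N\subseteq P_s/NP_s\,.
\end{equation}

\emph{The Picard lattice.}
Take $N=\kappa+1$. Then $\kappa$ is invertible modulo~$N$, and $P_s/NP_s$ consists of Galois invariants. Thus, \eqref{inv} shows that $I_N$ and~$P_s$ have the same rank. Being primitive, they coincide. Hence, $\Delta\leq\Delta_0$. By~\eqref{disc}, this bounds the discriminant of the Picard lattice.

\emph{The Brauer group.}
The Kummer sequence and unimodularity give isomorphisms of $G_{k'}$-modules
$$\Br(X_{\Qb})\cong\Hom(T,\Q/\Z)\cong(L_s/P_s)\otimes\Q/\Z\,.$$
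The orthogonal projection onto $T\otimes\Q$, multiplied by~$\Delta$, is a map $L_s/P_s\to T\subseteq L_s$. It is Galois equivariant after tensoring with~$\widehat\Z$. Its composition with $L_s\to L_s/P_s$ is multiplication by~$\Delta$.

Let $\beta$ be an invariant Brauer class of order~$N$. Then $\Delta\beta$ is the image of an element of $(L_s/NL_s)^{G_{k'}}$. Lemma~\ref{apriori} shows $\mu\Delta\beta=0$, so that $N\leq N_1$. Now \eqref{inv} applies and gives $\kappa\Delta\beta=0$. As $\rk T\leq21$,
$$\#\Br(X_{\Qb})^{G_k}\leq\#\Br(X_{\Qb})^{G_{k'}}\leq(\kappa\Delta_0)^{21}.$$
The constants $\kappa$ and~$\Delta_0$ depend only on $n$ and~$\varepsilon$.
\end{proof}

\begin{rems}
a) The order of $H^1(G_k,\Pic(X_{\Qb}))$ is absolutely bounded, since ${\rm GL}_\rho(\Z)$ has only finitely many conjugacy classes of finite subgroups. By the Hochschild-Serre spectral sequence, Theorem~\ref{thA} bounds the order of $\Br(X)$ modulo constant classes, too. This is the group considered in~\cite{VA}.

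b) For a polarized family of $K3$~surfaces, the construction in Remark~\ref{KSrem} gives a morphism from a finite \'etale covering of the base to~$S$. By \eqref{qf} and Lemma~\ref{comp}, $\log H(X_u)\leq c(h(u)+1)$ for the points~$u$ of bounded degree. Thus, Theorem~\ref{thA} holds for the naive height of an equation, as well.
\end{rems}

\section{Surfaces in $\bP^3$}

\subsection*{Formulation}

\begin{nota}
Let $d\geq9$ and $r:=\nu-d-1$. We identify the integral forms of degree~$d$ with~$\Z^\nu$ and write $\|.\|$ for the maximum norm. Implied constants may depend on~$d$. We suppose $B$ to be large.

A linear subspace of~$\bP^3$ over~$\Q$ corresponds to a primitive sublattice of~$\Z^4$. Its height is the covolume of that lattice. There are $O(t^4)$ lines and $O(t^4)$ planes of height at most~$t$ \cite{Sc}. For a rational line~$\ell$, let $I_\ell\subset\Z^\nu$ be the lattice of the forms vanishing on~$\ell$. It has rank~$r$. Put
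\begin{equation}\label{gamma}
\gamma_d:=\sum_\ell\frac{\vol_r\big((I_\ell\otimes\R)\cap[-1,1]^\nu\big)}{\covol(I_\ell)}\,.
\end{equation}
\end{nota}

\begin{ttt}\label{basis}
Let $P,Q$ be a reduced basis of the lattice of~$\ell$. Thus, $1\leq|P|\leq|Q|$ and $|P||Q|\asymp H(\ell)$. Define $\xi_i(F)$ to be the coefficient of $u^{d-i}v^i$ in $F(uP+vQ)$. Then $\xi_0,\ldots,\xi_d$ is a basis of the lattice of the integral linear functionals that annihilate~$I_\ell$. The angle between $P$ and~$Q$ is bounded away from $0$ and~$\pi$. By compactness,
\begin{equation}\label{orth}
\Big\|\sum_it_i\xi_i\Big\|\asymp\max_i|t_i|\,|P|^{d-i}|Q|^i.
\end{equation}
A primitive lattice and its annihilator have the same covolume. Therefore, $\covol(I_\ell)\asymp H(\ell)^{d(d+1)/2}$. In particular, the series~\eqref{gamma} converges.
\end{ttt}

\begin{ttt}\label{two}
We will use the elementary estimate that a complex affine variety of dimension~$m$ and degree~$D$ has $O(DB^m)$ integral points of norm at most~$B$.

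For example, two skew lines impose $2d+2$ conditions on a form and depend on eight parameters. Two intersecting lines impose $2d+1$ conditions and depend on seven. Hence, the forms vanishing on more than one complex line lie in codimension at least $2d-6$. Only $O(B^{r-1})$ of them are integral of norm at most~$B$.
\end{ttt}

\subsection*{Lines of large height}

The height of a line on a smooth surface may be much larger than that of the surface. For this reason, we count modulo a prime of size about~$B^2$.

\begin{lem}\label{large}
Put $H_0:=c_4B^{1/d}$ for a sufficiently small constant $c_4>0$. Then $O(B^{r-1})$ integral forms with $\|F\|\leq B$ vanish on a rational line of height greater than~$H_0$.
\end{lem}

\begin{proof}
Choose a prime~$q$ with $B^2/12\leq q\leq B^2/6$ and put $R:=q/B$. Then $R\asymp B$ and $6R^2\leq q$. Call a line~$\lambda$ over~$\F_q$ \emph{small} if it is the reduction of a rational line of height at most~$H_0$.

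Suppose that $F$ vanishes on a line of height greater than~$H_0$ that has the same reduction as a line~$\ell$ of height at most~$H_0$. In the notation of~\ref{basis}, the integers $\xi_i(F)$ are divisible by~$q$ and of size $O(BH_0^d)$. For $c_4$ small, they vanish. Thus, $F$ vanishes on two lines, and \ref{two} applies.

It remains to count the forms whose reduction vanishes on a line~$\lambda$ that is not small. For each~$\lambda$, these form a sublattice of index $q^{d+1}$ in~$\Z^\nu$. Choose a Schwartz function $w\geq0$ on~$\R^\nu$ such that $w\geq1$ on $[-1,1]^\nu$ and $\widehat w$ is supported in $[-1,1]^\nu$. Apply Poisson summation to $w(F/B)$ on each of the sublattices. We see that the number of forms is
\begin{equation}\label{poisson}
O\big(B^\nu q^{-d-1}Z\big)\,.
\end{equation}
Here, $Z$ counts the pairs $(\lambda,\xi)$ such that $\lambda$ is not small, $\xi$ is an integral linear functional with $\|\xi\|\leq R$, and $\xi$ modulo~$q$ annihilates the forms vanishing on~$\lambda$. We claim that $Z=O(R^d)$.

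With every monomial~$\phi$ of degree $d-1$, associate the \emph{column}
$$\big(\xi(x_0\phi),\ldots,\xi(x_3\phi)\big)\in\Z^4.$$
The columns have norm at most~$R$. They lie in the lattice $M_\lambda$ of the vectors that reduce into the cone over~$\lambda$. Let $E\subseteq\Q^4$ be their span. Then $\xi$ annihilates all forms vanishing on~$E$.

The lattice $M_\lambda$ has index~$q^2$, while the determinant of four columns is at most $24R^4<q^2$ in absolute value. Hence, $\dim E\leq3$. Further, the $2\times2$ minors are less than~$q$ in absolute value. Thus, when $\dim E\geq2$, the reductions of the columns span~$\lambda$. We distinguish four cases.

i) $\dim E=0$. Then $\xi=0$. There are $O(q^4)=O(R^8)$ pairs.

ii) $\dim E=1$. Let $P$ be a primitive vector in~$E$. Then $\xi$ is an integral multiple of $F\mapsto F(P)$. There are $O(\sum_PR/|P|^d)=O(R)$ such functionals. The line~$\lambda$ passes through the reduction of~$P$. We find $O(Rq^2)=O(R^5)$ pairs.

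iii) $\dim E=2$. Then $E$ is a rational line~$\ell$ reducing to~$\lambda$, so that $H(\ell)>H_0$. We have $\xi=\sum t_i\xi_i$, and $t_i\neq0$ for some $i\geq1$. By~\eqref{orth}, $H(\ell)\ll|P|^{d-1}|Q|\ll R$. There are $O(R^2/H(\ell))$ choices for $(t_0,t_1)$. If $t_i\neq0$ is possible for some $i\geq2$ then $H(\ell)^2\ll|P|^{d-2}|Q|^2\ll R$, and there are $O(R/H(\ell)^2)$ choices for each of $t_2,\ldots,t_d$. The number of pairs is, therefore,
$$\ll\sum_{H_0<H(\ell)\ll R}\Big(\frac{R^2}{H(\ell)}+\frac{R^{d+1}}{H(\ell)^{2d-1}}\Big)\ll R^5+R^{d+1}H_0^{5-2d}\ll R^d.$$

iv) $\dim E=3$. Then $E$ is a rational plane, and $\lambda$ is one of the $O(q^2)$ lines in its reduction. The lattice $E\cap M_\lambda$ has covolume $qH(E)$ and contains three independent vectors of norm at most~$R$. Hence, it contains $O(R^3/qH(E))=O(R/H(E))$ vectors of norm at most~$R$.

Two of the variables, say $x_0$ and~$x_1$, are coordinates on~$\lambda$. The $d+1$ values $\xi(x_0^{d-i}x_1^i)$ determine $\xi$ modulo~$q$ and, therefore, $\xi$ itself. Any two consecutive ones occur in a common column. Thus, $\xi$ is determined by $j:=\lceil(d+1)/2\rceil$ of its columns. As $j\geq5$, the number of pairs is
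$$\ll q^2\sum_E\big(R/H(E)\big)^j\ll R^{4+j}.$$
For $d\geq9$, one has $4+j\leq d$.

The claim is proven. It shows that \eqref{poisson} is $O(B^{\nu-2(d+1)+d})=O(B^{r-1})$.
\end{proof}

\subsection*{Lines of small height}

\begin{prop}\label{lines}
The number of integral forms with $\|F\|\leq B$ that define a smooth surface containing a complex line is $\gamma_dB^r+O(B^{r-1})$. All but $O(B^{r-1})$ of these surfaces contain a rational line.
\end{prop}

\begin{proof}
The number of lines on a smooth surface of degree~$d$ is bounded. If there is only one, it is rational. By \ref{two} and Lemma~\ref{large}, it suffices to count the pairs $(\ell,F)$ such that $H(\ell)\leq H_0$ and $F\in I_\ell$ is smooth of norm at most~$B$.

The ideal of~$\ell$ is generated by two integral linear forms of norm $O(H(\ell))$. Thus, all successive minima of~$I_\ell$ are $O(H(\ell))$. Consequently, the number of $F\in I_\ell$ with $\|F\|\leq B$ is
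$$\frac{\vol_r\big((I_\ell\otimes\R)\cap[-1,1]^\nu\big)}{\covol(I_\ell)}\,B^r+O\Big(\frac{H(\ell)}{\covol(I_\ell)}\,B^{r-1}\Big).$$
The discriminant does not vanish identically on~$I_\ell$, as the Fermat surface contains a line. Counting its zeros in the coordinates given by a reduced basis, we see that the singular forms are absorbed by the same error term. By~\ref{basis}, the sum of the error terms is $O(B^{r-1})$. Finally, the lines of height greater than~$H_0$ contribute $O(H_0^{4-d(d+1)/2})=O(B^{-1})$ to~$\gamma_d$.
\end{proof}

\subsection*{The other components}

We need the following theorem of C.~Voisin~\cite{Vo}, which extends earlier work of M.~Green~\cite{Gr} and herself.

\begin{fac}\label{voisin}
Let $d\geq5$. In the space of smooth complex surfaces of degree~$d$ in~$\bP^3$, those of Picard rank greater than~$1$ form a countable union of irreducible closed subvarieties. One of them consists of the surfaces containing a line. All the others have codimension at least $2d-7$.
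\end{fac}

\begin{proof}[Proof of Theorem~\ref{thB}]
A line on a smooth surface of degree~$d$ has self-intersection number $2-d<0$. Hence, the surfaces counted in Proposition~\ref{lines} have geometric Picard rank greater than~$1$.

To count the others, apply Theorem~\ref{thC} to the family of all smooth surfaces of degree~$d$, with $n=1$. Let $F$ be an integral form with $\|F\|\leq B$ that defines a smooth surface of geometric Picard rank greater than~$1$ without lines. It lies on one of $O(B^\varepsilon)$ irreducible varieties~$Y$ of bounded degree, on which the Picard rank exceeds~$1$ everywhere. As $\C$ is uncountable, $Y$ is contained in one of the subvarieties of Fact~\ref{voisin}. This cannot be the first, since $F\in Y$. Thus, the cone over~$Y$ has dimension at most $\nu-2d+7$. For $d\geq9$, this is at most $r-1$. By~\ref{two}, there are $O(B^{r-1+\varepsilon})$ such forms altogether.
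\end{proof}

\end{document}
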